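\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath,times,hyperref}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Dom}{\mathrm{Dom}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]

\begin{document}

\title{Progressions, arrays and their characters in finite groups of Lie type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In finite abelian groups, irregularities in the distribution of arithmetic progressions are described by nilspaces. We prove that in $SL_d(\mathbb{F}_q)$ with $d$ fixed, and in finite simple groups of Lie type of bounded rank, there are no such irregularities for progressions of any length. If $A$ has density $\alpha$, then for all but a vanishing proportion of the elements $g$, the set of $x$ with $x,xg,\dots,xg^k\in A$ has density $\alpha^{k+1}+o(1)$. This was known for three terms, and for four terms in $SL_2$ when $g$ is restricted to diagonalizable elements. We also show that bounded functions of mean zero have small Gowers norms of every order on almost all cosets of maximal tori. The main tool is a two-dimensional, probabilistic substitute for the gluing axiom of nilspaces, which does not need commuting directions.
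\end{abstract}

\tableofcontents

\section{Introduction}

We first describe the groups that we work with.

\begin{definition}\label{adm} A sequence of finite groups $G_n$ is {\bf admissible} if the following hold.
\begin{enumerate}
\item The smallest dimension of a nontrivial irreducible complex representation of $G_n$ tends to infinity.
\item The sum $\sum_\chi\chi(1)^{-2}$ over the irreducible characters of $G_n$ is bounded.
\item There are a constant $r$ and a conjugation invariant probability distribution on abelian subgroups of $G_n$ with at most $r$ generators, called {\bf tori}, such that a uniform element of a random torus is within total variation distance $o(1)$ of a uniform element of $G_n$.
\end{enumerate}
\end{definition}

The main examples are the groups $SL_d(\mathbb{F}_q)$ with $d$ fixed and $q\to\infty$, and the other simply connected groups of Lie type of bounded rank (section \ref{lie}).

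In abelian groups the number of progressions in a set is controlled by the uniformity norms of Gowers \cite{Go1}. The functions with large uniformity norm are described by the nilspaces of Antol\'{\i}n Camarena and Szegedy \cite{AS}; see \cite{CS}, and \cite{CGS} for the recent reduction to nilmanifolds. Gowers \cite{Go2} showed that the ordinary Fourier obstruction disappears in groups with the first property above, which he called quasirandom, and he asked about progressions $x,xg,xg^2$ in them. Tao \cite{Ta1} proved that these progressions mix in $SL_d(\mathbb{F}_q)$. This was extended to simple groups by Peluse \cite{Pe} and to all quasirandom groups by Bhangale, Harsha and Roy \cite{BHR}. For four terms, Tao proved mixing in $SL_2(\mathbb{F}_q)$ when $g$ is restricted to the elements that are diagonalizable over $\mathbb{F}_q$. To our knowledge mixing for four or more terms with unrestricted $g$ was open, even in $SL_2(\mathbb{F}_p)$. We prove it for every length.

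\begin{theorem}\label{prog} Let $G_n$ be admissible and let $n_0,\dots,n_k$ be distinct integers. Then, uniformly over functions $f_i:G_n\to\mathbb{C}$ with $|f_i|\leq1$,
$$\E_{g\in G_n}\Bigl|\E_{x\in G_n}\prod_{i=0}^kf_i(xg^{n_i})-\prod_{i=0}^k\E f_i\Bigr|=o(1).$$
\end{theorem}

The statement passes to quotient groups, so it holds for finite simple groups of Lie type of bounded rank. In particular a subset of density $\alpha$ in such a group $G$ contains $(\alpha^{k+1}+o(1))|G|^2$ progressions $x,xg,\dots,xg^k$.

\begin{theorem}\label{gow} Let $G_n$ be admissible and $s\geq1$. Let $T$ be a random torus and $x$ a random element of $G_n$. Then, uniformly over $f:G_n\to\mathbb{C}$ with $|f|\leq1$ and $\E f=0$,
$$\E_{T,x}\,\|t\mapsto f(tx)\|_{U_s(T)}=o(1).$$
\end{theorem}

Both are special cases of a relative statement, theorem \ref{rel}. The proof gives no rate of convergence, and it does not cover alternating groups or groups of unbounded rank.

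The abelian theory cannot be applied directly, since two random differences $h,h'$ do not commute and so do not span a cube. What remains is the two-dimensional array $x_{ij}=h^ih'^jx$, in which every row and every column is a progression. The paper has two parts. The first studies abstract arrays of random variables, and its main topics are the following.

\begin{enumerate}
\item We give an axiom system for arrays in terms of conditional independence.
\item We show that a row character and a column character with a common entry glue to a character of the whole array.
\item We show that if the row and the column through an entry carry dependence in a common direction, then there is an exact multiplicative relation along a column.
\end{enumerate}

The second part studies progressions in ultraproducts, and its main topics are the following.

\begin{enumerate}
\item We extend a counterexample so that its array satisfies the axioms.
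\item We show that the resulting characters form a module for a group covering $G$.
\item We show that a bounded power of every element acts unipotently on this module. A theorem of Zelmanov then contradicts quasirandomness.
\end{enumerate}

Several ideas are taken from earlier work. Relative weak mixing is due to Furstenberg \cite{Fu}, and our closure operation follows Tao's uniformly almost periodic functions \cite{Ta2}. Passing to an extension that cannot be improved further is Austin's method of sated extensions \cite{Au}. Ultraproducts of quasirandom groups were used by Bergelson and Tao \cite{BT}. Markov operators are a standard tool for pairwise independent joinings \cite{Ry}. The recent solution of Rokhlin's problem \cite{OA} also passes from pairwise to joint independence, for $\Z$-actions; we do not use it.

\subsection{The role of the results in higher order Fourier analysis}

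On an abelian group, a function with small $U_s$ norm does not correlate with $(s-1)$-step nilspace polynomials of bounded complexity. Theorem \ref{gow} therefore says that a bounded function of mean zero on $G_n$ can have higher order Fourier structure on only a vanishing proportion of the cosets of tori.

The proof does not use an inverse theorem. What it takes from nilspace theory is the principle that compatible ways of completing a configuration force an abelian group to appear. In \cite{AS} the first instance is that one-step nilspaces are abelian groups. An older instance is Toyoda's theorem on medial quasigroups \cite{To}. Proposition \ref{exist} is a version in which the completions are random and no uniqueness is assumed.

\subsection{Groups of Lie type as admissible groups}\label{lie}

Let $G={\bf G}^F$, where ${\bf G}$ is a simple, simply connected algebraic group of rank at most $r$ and $F$ is a Steinberg endomorphism. Let $|G|\to\infty$. The first condition of definition \ref{adm} is a theorem of Landazuri and Seitz \cite{LS}. The second holds because $\sum_\chi\chi(1)^{-2}\to1$ for finite quasisimple groups \cite{LiS}.

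For the third, take the centralizer of a random regular semisimple element. It is the group of $F$-fixed points of a maximal torus \cite{MT}, so it is abelian with at most $r$ generators. The regular semisimple elements have proportion $1-o(1)$ in $G$ and in each of these subgroups. Hence a random element of a random torus takes each regular semisimple value with probability $(1+o(1))/|G|$.

\section{Abstract arrays}

Throughout this part $k\geq2$, indices range over $\{0,\dots,k\}$, and probability spaces are standard.

\subsection{Couplings and characters}

\begin{definition} A {\bf coupling} is a joint law of random variables $x_0,\dots,x_k$ such that any $k$ of them are independent. A {\bf character} of the coupling is a tuple $(a_0,\dots,a_k)$ of unimodular functions, each taken up to a constant factor, such that $\prod_ia_i(x_i)$ is almost surely constant. Two components of one character are called {\bf partners}.
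\end{definition}

\begin{lemma}\label{char} The components of a character are either all constant or all of mean zero. Characters form a group, and each component determines the others.
\end{lemma}

\begin{proof} Put $m_i=|\E a_i|$. Independence gives $m_i=\prod_{j\neq i}m_j$ for every $i$. If one $m_i$ is nonzero then all are. In that case $m_0=m_0\prod_{j\geq2}m_j^2$, so $m_2=1$, and then every $m_j$ is $1$. Applying this to the quotient of two characters gives the last claim.
\end{proof}

For a coupling and a position $i$ we define a positive operator $N$ on functions of $x_i$ with mean zero by
$$\langle Nf,f\rangle=\|\E(f(x_i)\,|\,x_j,\ j\neq i)\|_2^2.$$
It vanishes exactly when the coupling is the product measure.

\subsection{The axioms and gluing}

\begin{definition}\label{array} An {\bf array} is a joint law of variables $x_{ij}$ whose rows and columns are couplings, and which satisfies the following for every entry $(i,j)$.
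\begin{enumerate}
\item The rows other than row $i$ are independent.
\item Given these rows, the variables $x_{il}$ with $l\neq j$ are independent, and the law of $x_{il}$ is its conditional law given the rest of column $l$.
\end{enumerate}
\end{definition}

Thus the law of the array with any one entry removed is determined by the row and column couplings.

\begin{lemma}[Gluing]\label{glue} If a function of $x_{ij}$ is a component both of a character of row $i$ and of a character of column $j$, then these extend to a matrix of functions in which every row and every column is a character.
\end{lemma}

\begin{proof} Say $i=j=0$, and let $(a_{0j})_j$ and $(a_{i0})_i$ be the two characters. Up to a constant,
$$\prod_{j\geq1}a_{0j}(x_{0j})=\prod_{i\geq1}a_{i0}(x_{i0}).$$
Given rows $1,\dots,k$, the right side is fixed and the factors on the left are independent. So each factor is fixed, that is, $a_{0j}(x_{0j})=A_j(x_{1j},\dots,x_{kj})$.

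The entries $x_{ij}$ with $i,j\geq1$ are independent, and given them the variables $x_{10},\dots,x_{k0}$ are independent. The same reasoning gives $a_{i0}(x_{i0})=B_i(x_{i1},\dots,x_{ik})$. Now $\prod A_j=\prod B_i$ up to a constant. Fixing all columns but one shows that $A_j=\prod_i\overline{a_{ij}(x_{ij})}$ for some unimodular $a_{ij}$. Fixing all rows but one then shows that $B_i$ is a constant multiple of $\prod_j\overline{a_{ij}(x_{ij})}$.
\end{proof}

\subsection{Commuting squares}

Let $H_{ij}$ be the Hilbert space of functions of $x_{ij}$ with mean zero. We look at the square formed by rows $0,1$ and columns $0,1$, and group the other entries as
$$u=(x_{i0})_{i\geq2},\quad\hat u=(x_{i1})_{i\geq2},\quad v=(x_{0j})_{j\geq2},\quad\hat v=(x_{1j})_{j\geq2},\quad w=(x_{ij})_{i,j\geq2}.$$
By the axioms, any three of $u,\hat u,v,\hat v$ are independent, each of them is independent of $w$, and the pairs $(u,\hat u)$ and $(v,\hat v)$ are independent given $w$.

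The four sides of the square give conditional expectation operators
$$P:H_{10}\to H_{00},\quad\hat P:H_{11}\to H_{01},\quad Q:H_{01}\to H_{00},\quad\hat Q:H_{11}\to H_{10},$$
depending on $u,\hat u,v,\hat v$ respectively. For example $Pg=\E(g(x_{10})\,|\,x_{00},u)$.

\begin{lemma} Almost surely
\begin{equation}\label{square}
P\hat Q=Q\hat P,\qquad Q^*P=\hat P\hat Q^*.
\end{equation}
\end{lemma}

\begin{proof} Condition on all entries outside the square. The conditional expectation of $g(x_{11})$ given $x_{00}$ is $P\hat Qg$ by the axioms at $(0,1)$, and it is $Q\hat Pg$ by the axioms at $(1,0)$. The conditional expectation of $g(x_{10})$ given $x_{01}$ is $Q^*Pg$ by the axioms at $(1,1)$, and it is $\hat P\hat Q^*g$ by the axioms at $(0,0)$.
\end{proof}

For a bounded function $\phi$ put $P_\phi=\E_u\phi(u)P$. Its kernel is $\E(\phi(u)\,|\,x_{00},x_{10})$, so it is a Hilbert--Schmidt operator. Let $\mathfrak A$ be the von Neumann algebra on $H_{00}$ generated by the operators $P_\phi P_\psi^*$. It contains $PP'^*$ for almost every pair $u,u'$, where $P'$ is the operator at $u'$. Define $\mathfrak B$ from $Q$ in the same way.

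\begin{lemma}\label{orth} The algebras $\mathfrak A$ and $\mathfrak B$ commute. At any entry of an array, a component of a row character and a component of a column character are either proportional or orthogonal.
\end{lemma}

\begin{proof} Take two copies of $(u,\hat u)$ and two copies of $(v,\hat v)$, all independent given $w$. Then $u,u',v,v'$ are independent. By (\ref{square}) we have $PP'^*Q=P\hat Q\hat P'^*=Q\hat P\hat P'^*$. Using this and its adjoint,
$$PP'^*QQ'^*=Q\hat P\hat P'^*Q'^*=QQ'^*PP'^*.$$

Let $(a_i)$ be a nonconstant character of column $0$ and put $\phi=\prod_{i\geq2}a_i$. Then $P_\phi g$ is a unimodular constant times $\langle g,a_1\rangle\overline{a_0}$, so $P_\phi P_\phi^*$ is the projection onto $\overline{a_0}$. The same holds for rows. Commuting projections of rank one are equal or orthogonal.
\end{proof}

\subsection{Existence of characters}

Let $N=\E PP^*$ and $N'=\E QQ^*$. These are the operators of column $0$ and of row $0$ at the entry $(0,0)$.

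\begin{proposition}\label{exist} If $NN'\neq0$ then column $2$ has a nonconstant character.
\end{proposition}

\begin{proof} Let $K_P,K_Q\subseteq H_{00}$ be the closures of the ranges of $N$ and $N'$. Let $\hat K\subseteq H_{10}$ be the closure of the range of $\E\hat Q\hat Q^*$. Since $N\in\mathfrak A$ and $N'\in\mathfrak B$ commute, $K=K_P\cap K_Q$ is nonzero and is invariant under both algebras.

\medskip\noindent{\it Step 1: constant operators.} By (\ref{square}), $PP^*Q=Q\hat P\hat P^*$. The variables $u,\hat u,v$ are independent, so the left side does not depend on $u$. Hence $PP^*=N$ on $K_Q$. In the same way $QQ^*=N'$ on $K_P$, and on $\hat K$ the operator $P^*P$ equals a constant operator $\hat N$.

Again by (\ref{square}), $P^*K_Q\subseteq\hat K$ and $P\hat K\subseteq K_Q$. So on $K$ we have $NPP'^*=P\hat NP'^*$. Taking adjoints and exchanging $u$ with $u'$ shows that $N$ commutes with $\mathfrak A$ on $K$.

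\medskip\noindent{\it Step 2: a common eigenvector.} Take two copies of $(u,v)$ that are independent given $(\hat u,\hat v)$. Then $u,u'$ are independent, so are $v,v'$, and $P\hat Q\hat Q^*P'^*=Q\hat P\hat P^*Q'^*$. Since $P\hat Q\hat Q^*=QQ^*P=N'P$ and $Q\hat P\hat P^*=PP^*Q=NQ$, this reads
\begin{equation}\label{same}
N'PP'^*=NQQ'^*.
\end{equation}

Replacing row $1$ by row $i$ gives algebras $\mathfrak A_1,\dots,\mathfrak A_k$, with the same $N$, $N'$ and $\mathfrak B$. On $K$ the right side of (\ref{same}) commutes with each $\mathfrak A_i$. So does $N'$, which is injective on $K$. It follows that on $K$ the algebras $\mathfrak A_i$ are commutative and commute with each other. By symmetry $\mathfrak B$ is commutative on $K$. Some compact operator $P_\phi P_\phi^*$ is nonzero on $K$, so all these algebras have a common unit eigenvector $f\in K$.

\medskip\noindent{\it Step 3: rank one.} Let $V\subseteq\hat K$ be the closed span of the essential range of $u\mapsto P^*f$. Almost every $P$ maps $V$ into $\mathbb{C}f$. For $g\in V$ we get
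$$\hat Ng=P^*Pg=\langle g,P^*f\rangle P^*f.$$
The left side does not depend on $u$. Therefore $P^*f=\chi(u)g_1$ with $g_1\neq0$ and $|\chi|=1$. In other words $\E(f\,|\,x_{10},\dots,x_{k0})=g_1(x_{10})\chi(u)$. The same holds with any row $i$ in place of row $1$, so $\chi(u)=\prod_{i\geq2}\chi_i(x_{i0})$ with $|\chi_i|=1$.

Similarly $Q^*f=\eta(v)g_2$ with $g_2\neq0$ and $|\eta|=1$. The function $\eta$ has mean zero in the variable $x_{02}$, because any $k$ entries of row $0$ are independent.

\medskip\noindent{\it Step 4: the character.} The adjoint of the first identity in (\ref{square}) gives
$$\chi(u)\,\hat Q^*g_1=\eta(v)\,\hat P^*g_2.$$
The squared norm of this vector is $\langle N'Nf,f\rangle$, a positive constant. Since $\hat u$ and $\hat v$ are independent, $\hat Q^*g_1$ and $\hat P^*g_2$ are unimodular multiples of one fixed vector. We obtain unimodular functions $\hat\chi,\hat\eta$ with
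$$\chi(u)\hat\chi(\hat u)=\eta(v)\hat\eta(\hat v).$$

The two sides are independent given $w$, so both equal a function $\psi(w)$. The rows $i\geq2$ are independent. Conditioning on $(\hat u,w)$ and fixing a typical $\hat u$ therefore shows that $\psi(w)=\prod_{i\geq2}\psi_i(x_{i2},\dots,x_{ik})$, with $|\psi_i|=1$. The columns $2,\dots,k$ are independent as well. Fix typical values of columns $3,\dots,k$ in the identity $\eta(v)\hat\eta(\hat v)=\psi(w)$. What remains is a character of column $2$, and its component at $x_{02}$ has mean zero.
\end{proof}

\section{Arrays in ultraproducts}

Fix an admissible sequence and let $G$ be its ultraproduct, with Loeb measure. A {\bf $G$-space} is an ultraproduct of finite $G_n$-sets with invariant probability measures, or the inverse limit of a sequence of these under internal, equivariant, measure preserving maps. On an inverse limit, a function or a set of functions is called internal if it comes from one term.

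Products carry the Loeb measure of the internal product measure, for which Fubini's theorem holds (see \cite{BT}). The join $\vee$ of $\sigma$-algebras has its usual meaning, and can be much smaller than the Loeb algebra of a product. We write $\cI$ for the $\sigma$-algebra generated by the invariant internal sets.

\begin{lemma}\label{mix} For bounded $F,F'$ on a $G$-space and almost every $c\in G$,
$$\E(F\cdot F'\circ c\,|\,\cI)=\E(F|\cI)\,\E(F'|\cI).$$
\end{lemma}

\begin{proof} Let $d_n$ be the smallest dimension in definition \ref{adm}. In a unitary representation of $G_n$ without invariant vectors, Schur orthogonality gives $\E_c|\langle F,cF'\rangle|^2\leq\|F\|^2\|F'\|^2/d_n$. Apply this on each orbit.
\end{proof}

Fix $s\geq1$. Let $H$ be the $G$-space of tuples $h=(h_1,\dots,h_s)$ of independent uniform elements of one random torus, with $G$ acting by conjugation. For $n\in\Z^s$ put $h^n=\prod_lh_l^{n_l}$. If $n\neq0$ then $h^n$ is uniform on a subgroup of bounded index in the torus. So its law is absolutely continuous with respect to the Loeb measure of $G$.

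The density of the commutator of two uniform elements of $G_n$ has squared $L^2$ norm $\sum_\chi\chi(1)^{-2}$, by the formula of Frobenius. Hence iterated commutators of nonzero powers of independent random elements of $G$ also have absolutely continuous laws.

\subsection{Bases and their closures}

\begin{definition} A {\bf family} on a $G$-space $\Omega$ is an internal, $G$-invariant, uniformly bounded set of functions. A {\bf base} $\cY$ is a countable collection of families which includes the constants of modulus at most $1$ and is closed under conjugating a family and multiplying two families. We also write $\cY$ for the $\sigma$-algebra generated by the standard parts of these functions.
\end{definition}

Let $S$ be an internal probability space. We denote by $\cY_S$ the $\sigma$-algebra on $S\times\Omega$ generated by the functions $u_\sigma(\omega)$, where $\sigma\mapsto u_\sigma$ is an internal map from $S$ into one of the families. For $S=H$ these functions form a base on $\Omega\times H$, with the diagonal action. Note that $\cI$ comes from a base.

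\begin{lemma}\label{sect} For bounded $F$ on $S\times\Omega$ and almost every $\sigma$, the section of $\E(F|\cY_S)$ at $\sigma$ is $\E(F(\sigma,\cdot)|\cY)$.
\end{lemma}

\begin{proof} Sections of $\cY_S$-measurable functions are $\cY$-measurable. Suppose that $F$ is orthogonal to $\cY_S$. After approximating $F$ by an internal function, we can choose $u_\sigma$ internally in a given family so that it nearly maximizes $\mathrm{Re}\langle F(\sigma,\cdot),u_\sigma\rangle$. It follows that almost every section of $F$ is orthogonal to each of the countably many families.
\end{proof}

\begin{definition} An invariant $\sigma$-algebra $\cA\supseteq\cY$ is {\bf mixing} over $\cY$ if every bounded $\cA$-measurable $F$ with $\E(F|\cY)=0$ satisfies $\E(\overline F\cdot F\circ c\,|\,\cY)=0$ for almost every $c$. The base $\cY$ is {\bf closed} if the whole Loeb algebra is mixing over it.
\end{definition}

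A closed base contains $\cI$. For such an $F$ and uniformly bounded $\cY$-measurable functions $u_c$, expanding the square gives $\|\E_c(F\circ c)u_c\|_2=0$. Consequently
\begin{equation}\label{wm}
\E(F'\cdot F\circ c\,|\,\cY)=0\quad\text{for every bounded $F'$ and almost every $c$}.
\end{equation}

Let $\cY^+$ be the base generated by $\cY$ and the {\it dual functions} $\E_c(F\circ c)u_c$. Here $F$ is any internal function with $|F|\leq1$, and $c\mapsto u_c$ is any internal map into a family of $\cY$. The {\bf closure} of $\cY$ is the union of $\cY,\cY^+,\cY^{++},\dots$

\begin{lemma}\label{clos} The closure of a base is closed. Suppose that $\cA$ is mixing over $\cY$, and that a base $\cY'\supseteq\cY$ is independent of $\cA$ given $\cY$. Then so is the closure of $\cY'$.
\end{lemma}

\begin{proof} A function $F$ orthogonal to the closure is orthogonal to all its own dual functions. By lemma \ref{sect} this gives the first claim.

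Next we show that if $\cA$ is mixing over $\cY$, then it is independent of $\cY^+$ given $\cY$. Let $W$ be a product of $m$ dual functions, built from $F_1,\dots,F_m$, and of a function in a family of $\cY$. Changing variables,
$$W\circ c=\E_{c_1,\dots,c_m}\Bigl(\prod_lF_l\circ c_l\Bigr)u_{c,c_1,\dots,c_m},$$
where $u$ takes values in one family of $\cY$. Let $F$ be $\cA$-measurable and orthogonal to $\cY$. Then $\langle F,W\rangle=\E_c\langle F\circ c,W\circ c\rangle$, and this is zero by (\ref{wm}) applied for each fixed $c_1,\dots,c_m$.

If $\cY'$ is independent of $\cA$ given $\cY$, then $\cA\vee\cY'$ is mixing over $\cY'$, as one checks on products. By the previous paragraph $\cY'^+$ is also independent of $\cA$ given $\cY$. Now iterate.
\end{proof}

\subsection{Progressions over a base}

Let $n_0,\dots,n_k\in\Z^s$ be distinct. On $\Omega\times H$ put $x_i=h^{n_i}\omega$. Each $x_i$ is an equivariant measure preserving map to $\Omega$.

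\begin{theorem}\label{rel} Let $\cY$ be a closed base on a $G$-space $\Omega$. For all bounded $F_0,\dots,F_k$,
\begin{equation}\label{prod}
\E\Bigl(\prod_iF_i(x_i)\,\Big|\,\cY_H\Bigr)=\prod_i\E(F_i|\cY)(x_i).
\end{equation}
\end{theorem}

By lemma \ref{mix} the trivial base on $\Omega=G$ is closed. So theorem \ref{rel} says that for almost every $h$ the mean of $\prod_iF_i(h^{n_i}x)$ is the product of the means. Applied to the ultraproduct of a sequence of counterexamples, this proves theorem \ref{prog} (take $s=1$ and invert all group elements) and theorem \ref{gow} (let the $n_i$ run over $\{0,1\}^s$).

We prove theorem \ref{rel} by induction on $k$, for all $\Omega$, $\cY$ and $n_i$. The case $k=0$ is lemma \ref{sect}. The case $k=1$ follows from (\ref{wm}), since $h^{n_1-n_0}$ has an absolutely continuous law.

{\it For the rest of the paper we assume that $k\geq2$, that the theorem holds for $k$ points, and that it fails for $n_0,\dots,n_k$.} We may take $n_0=0$. By the induction hypothesis, the counterexample can be chosen with every $F_i$ orthogonal to $\cY$.

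Let $\cX_i$ be the $\sigma$-algebra of all measurable functions of $x_i$, and let $D$ be the closure of $\cY_H$.

\begin{lemma}\label{up} Let $\cA\supseteq\cY$ be invariant and let $I\subseteq\{0,\dots,k\}$. Suppose that (\ref{prod}), with $i$ restricted to $I$, holds for $\cA$-measurable functions. Then it also holds for them with $D$ in place of $\cY_H$. In particular, any $k$ of the $\cX_i$ are independent given $D$, and $\cX_i$ is independent of $D$ given $\cY(x_i)$.
\end{lemma}

\begin{proof} Let $\Phi=\prod_{i\in I}F_i(x_i)$ and $\Phi'=\prod_{i\in I}F_i'(x_i)$, with some $F_i$ orthogonal to $\cY$. Then
$$\E(\Phi'\cdot\Phi\circ c\,|\,\cY_H)=\prod_{i\in I}\E(F_i'\cdot F_i\circ c\,|\,\cY)(x_i),$$
which vanishes for almost every $c$. So the $\sigma$-algebra generated by $\cY_H$ and the $\cA(x_i)$, $i\in I$, is mixing over $\cY_H$. Apply lemma \ref{clos}.
\end{proof}

\subsection{Sated extensions}

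For $j\neq j'$, the {\bf $(j,j')$-extension} of $(\Omega,\cY)$ is the space $\Omega'=\Omega\times H$, mapped to $\Omega$ by $x_j$. Its base $\cY'$ is the closure of the base generated by $D$ and the bounded internal functions of $x_l$, for $l\neq j,j'$. By lemmas \ref{up} and \ref{clos}, $\cX_j$ is independent of $\cY'$ given $\cY(x_j)$. So functions orthogonal to $\cY$ stay orthogonal to $\cY'$, and a counterexample pulls back to a counterexample.

For bounded $F$ on $\Omega$ consider the projection
\begin{equation}\label{energy}
\E\Bigl(F(x_i)\,\Big|\,D\vee\bigvee_{l\neq i}\cX_l\Bigr).
\end{equation}
In an extension the $\sigma$-algebra in (\ref{energy}) can only grow. We call $(\Omega,\cY)$ {\bf sated} if these projections, for all $F$ and $i$, are unchanged in every $(j,j')$-extension.

\begin{lemma} There is a sated counterexample.
\end{lemma}

\begin{proof} Form a tower of extensions $(\Omega_m,\cY_m)$ in which every pair $(j,j')$ is used infinitely often. Take the inverse limit, with the union of the bases. The Loeb algebra of $\Omega_m$ is independent of the limit base given $\cY_m$. So the limit base is closed and the counterexample survives.

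Every family in a closure is produced by finitely many operations from data on one $\Omega_m$. Hence the $\sigma$-algebra in (\ref{energy}) for the limit is the increasing join of those for the $\Omega_m$. Likewise, the one for the $(j,j')$-extension of the limit is the increasing join of those for the $(j,j')$-extensions of the $\Omega_m$. For infinitely many $m$ the latter extension is $\Omega_{m+1}$. So the two projections have the same norm and are equal. This applies to $F$ from any stage, and so to all $F$.
\end{proof}

From now on $(\Omega,\cY)$ is a sated counterexample. Choose a measurable map $\xi$ from $\Omega$ to a standard Borel space which determines the $F_i$ and has the following property. If $F$ is a function of $\xi$, then (\ref{energy}) is measurable with respect to $D$ and the variables $\xi(x_l)$, $l\neq i$. Such a $\xi$ is obtained by adding countably many functions, countably many times.

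Let $\mu(\omega)$ be the conditional law of $\xi$ given $\cY$. Let $\lambda$ be the conditional law of $(\xi(x_i))_i$ given $D$. By lemma \ref{up}, $\lambda$ is a random coupling with marginals $\mu(x_i)$. With positive probability it is not the product measure.

On the space $\Omega\times H\times H$, with points $(\omega,h',h)$, put
$$x_{ij}=h^{n_i}h'^{\,n_j}\omega.$$
By {\it row $i$} we mean the point $h^{n_i}(\omega,h')$ of $\Omega\times H$, and by {\it column $j$} the point $(h'^{\,n_j}\omega,h)$. The progressions attached to these points are $(x_{ij})_j$ and $(x_{ij})_i$. Each row and each column has the law of $\Omega\times H$, and each row is independent of $h$. For fixed $h$, column $j$ is a function of any one of its entries. Let $\cD$ be the closure of $D_H$.

\begin{lemma}\label{isarray} Given $\cD$, the variables $\xi(x_{ij})$ almost surely form an array. Its row and column couplings are the values of $\lambda$ at the rows and columns. The values of $\lambda$ at row $i$ and at column $j$ are independent given $\cY(x_{ij})$.
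\end{lemma}

\begin{proof} Lemma \ref{up} for the pair $(\Omega\times H,D)$ gives the first axiom and the laws of the rows.

Fix $(i,j)$ and $l\neq j$. In the $(l,j)$-extension, the $\sigma$-algebra in (\ref{energy}) contains $\cD$, the rows other than $i$, and all entries of the columns other than $l$ and $j$. By satedness, the conditional law of $\xi(x_{il})$ given all of these is its law under $\lambda(\text{column }l)$ given the rest of that column. This gives the second axiom and the laws of the columns.

Finally, column $j$ is a function of $(x_{ij},h)$. Given $(x_{ij},h)$, the law of $\lambda(\text{row }i)$ is its law given $\cY(x_{ij})$, by lemma \ref{up}.
\end{proof}

At the entry $(0,0)$, the operators $N$ and $N'$ of proposition \ref{exist} are independent and identically distributed given $\cY(x_{00})$. Their conditional mean is a positive operator which is not almost surely zero, and its square is the conditional mean of $NN'$. So $NN'\neq0$ with positive probability. By proposition \ref{exist}, {\it $\lambda$ has a nonconstant character with positive probability}.

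\subsection{Transport of characters}

The characters of $\lambda$ form a countable set, which can be enumerated measurably by the Lusin--Novikov theorem. Take two samples of $\lambda$, drawn independently from its laws given $\cY$ at two positions $i$ and $j$, over the same point $\omega$. By lemmas \ref{orth} and \ref{isarray}, the corresponding components of their characters are proportional or orthogonal in $L^2(\mu(\omega))$.

A random point of a separable metric space which is almost surely equal to, or at distance at least $1$ from, an independent copy takes only countably many values. So there is a countable orthonormal set $M(\omega)$ of unimodular functions modulo constants, depending $\cY$-measurably on $\omega$, with two properties. Almost surely every nonconstant $i$-th component of a character of $\lambda$ lies in $M(x_i)$. Every element of $M(\omega)$ occurs in this way with positive conditional probability.

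Enumerate $M(\omega)$ measurably. The event that given elements of $M(x_j)$ and $M(x_{j'})$ are partners is $D$-measurable. By lemma \ref{up}, its probability given $\cX_j\vee\cX_{j'}$ is measurable with respect to $\cY(x_j)\vee\cY(x_{j'})$. Choose a $\cY$-measurable variable $y$, with values in a standard Borel space, such that:
\begin{itemize}
\item $y$ determines $\mu$ and the enumerated set $M$;
\item all the probabilities just mentioned are functions of $(y(x_j),y(x_{j'}))$;
\item $y$ determines its own conditional law $z$ given $\cI$.
\end{itemize}

Let $\cM$ be the set of pairs $m=(y,b)$ with $b\in M(y)$. For each value of $z$ we give it the product of $z$ and counting measure. Let $K(m,m')$ be the sum, over all $j\neq j'$, of the above probability that $m$ at position $j$ and $m'$ at position $j'$ are partners. The kernel $K$ is symmetric and bounded. For almost every $m$, the function $K_m=K(m,\cdot)$ has integral in $(0,k(k+1)]$.

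Let $p$ be the conditional law of $(\lambda,y(x_0),\dots,y(x_k))$ given $\cI_H$. It determines $z$. By lemma \ref{mix}, any two of the $y(x_i)$ are independent under $p$, each with law $z$. In particular, under $p$ the pairs of partners have an absolutely continuous law on $\cM\times\cM$, and for almost every $p$ this law is carried by $\{K>0\}$.

\begin{lemma}\label{transport} For almost every $p$ there is a set $\Dom(p)\subseteq\cM$ with the following properties.
\begin{enumerate}
\item Almost surely under $p$, the nonconstant $i$-th components of the characters of $\lambda$ are exactly the points of $\Dom(p)$ over $y(x_i)$.
\item $K$ vanishes almost everywhere between $\Dom(p)$ and its complement.
\item If $m$ at position $i$ has the partner $\tilde m$ at position $i'$, then $K_{\tilde m}$ is almost surely determined by $p,i,i'$ and $K_m$.
\end{enumerate}
\end{lemma}

\begin{proof} Consider the values of $(\lambda,y(x_0),\dots,y(x_k))$ at two columns $j\neq j'$. For fixed $h$ they are functions of $x_{0j}$ and of $x_{0j'}$. So by lemma \ref{mix}, given $p$, they are independent with law $p$.

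Let $m,m'$ lie over $y(x_{ij}),y(x_{ij'})$. Suppose that $m$ has a partner $\tilde m$ at position $i'$ in column $j$. By lemma \ref{glue}, $m$ and $m'$ are partners in row $i$ if and only if $m'$ has a partner $\tilde m'$ at position $i'$ in column $j'$ and $\tilde m,\tilde m'$ are partners in row $i'$.

We take the probability of this event given $p$ and the data of the two columns. For fixed $h$ these data are measurable with respect to $\cX_j\vee\cX_{j'}$ on row $i$, and also on row $i'$. So the two descriptions of the event give the $(j,j')$ terms of $K(m,m')$ and of $K(\tilde m,\tilde m')$. Now sum over $j\neq j'$. For two independent samples from $p$, and $m$ an $i$-th component in the first sample, we obtain
\begin{equation}\label{kernel}
K(m,m')=\begin{cases}K(\tilde m,\tilde m')&\text{if $m'$ is an $i$-th component in the second sample,}\\0&\text{otherwise.}\end{cases}
\end{equation}

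Let $\phi_i(m)$ be the probability under $p$, given $y(x_i)$, that $m$ is an $i$-th component. By (\ref{kernel}) and symmetry, $K$ vanishes between $\{\phi_i>0\}$ and $\{\phi_i<1\}$. Since $K_m\neq0$, these sets are disjoint, so $\phi_i$ is an indicator function. Its support does not depend on $i$, because partners are joined by $K$. This proves the first two claims.

For the third, $K_{\tilde m}$ vanishes outside $\Dom(p)$. At a point $\tilde m'$ of $\Dom(p)$, equation (\ref{kernel}) says that it equals the conditional mean under $p$ of $K_m(m')$, where $m'$ is the partner of $\tilde m'$ at position $i$.
\end{proof}

Call a level set of the map $m\mapsto K_m\in L^2(\cM)$ a {\bf block}. By lemma \ref{transport}, $\Dom(p)$ is a union of blocks. Moreover, passing from position $i$ to position $i'$ maps the fiber of each block in $\Dom(p)$ bijectively onto the fiber of another block, which depends only on $p$.

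Since $y(x_i)$ and $y(x_{i'})$ are independent under $p$, the image block meets almost every fiber. So for each $z$, countably many blocks of measure at least $1$ cover $\cM$, and we number them measurably in $z$. Each block has finite measure, because $K_m\neq0$ is constant on it and $\int K(m,m')\,dm$ is bounded. Hence its fibers are finite.

Fix blocks $\cS_0,\dots,\cS_k$ which contain the components of a character with positive probability. Let $Z\subseteq\Omega$ be the invariant set on which this probability, given $z$, is positive. Put
$$B=\{(\omega,h):\omega\in Z,\ \cS_0\subseteq\Dom(p)\}.$$
The set $B$ is $\cI_H$-measurable, and its probability given $\cI$ is positive on $Z$. By the second claim of lemma \ref{transport}, blocks that contain partners with positive probability lie in $\Dom(p)$ for the same $p$. So $\cS_0$ can be replaced by any $\cS_i$ in the definition of $B$.

\begin{lemma}\label{inv} The set $B$ is invariant under the diagonal action of $G$.
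\end{lemma}

\begin{proof} Suppose that row $0$ and column $0$ both lie in $B$. An element of $\cS_0$ over $x_{00}$ is then a component of a row character and of a column character. By lemma \ref{glue}, its partner at $x_{10}$ is a component of a character of row $1$. The block of this partner lies in $\Dom(p)$ for the same $p$ as $\cS_0$. So row $1$ lies in $B$.

Thus over almost every orbit in $Z$, the set $B$ is invariant under $c=h^{n_1}$ for a set of $h$ of positive measure. Let $\beta$ be the probability of $B$ given the invariant $\sigma$-algebra of $\Omega\times H$. By lemma \ref{mix} on $\Omega\times H$, the functions $\beta^2$ and $\beta$ have the same mean over these orbits. So $\beta$ is an indicator function.
\end{proof}

\subsection{Flat sections}

We now need translates by arbitrary elements of $G$, so we restate the results without $\xi$.

Two unimodular functions $b,b'$ on $\Omega$ define the same {\bf phase} at $\omega$ if $|\E(b\overline{b'}|\cY)|(\omega)=1$. A {\bf section} $\cS$ is a $\cY$-measurable choice, for each $\omega\in Z$, of a finite set of phases taken from a fixed countable list of functions. Blocks are sections, since an element of $M(\omega)$ can be evaluated at $\xi(\omega)$. The translate $c\cS$ is given by the functions $b\circ c^{-1}$. The product of two sections consists of all products of their phases.

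We say that $b_0$ is {\bf matched} with $b_1$ at a point of $\Omega\times H$ if $|\E(\prod_ib_i(x_i)|D)|=1$ there, for some unimodular $b_2,\dots,b_k$. Apply lemma \ref{char} to the conditional law given $D$. It shows that matching is multiplicative and injective on phases, and that a matched phase is either trivial or orthogonal to $\cY$.

\begin{definition} A section $\cS$ is {\bf flat} if $B$ has a countable $\cI_H$-measurable partition such that, on each part, matching is a bijection from $\cS(x_0)$ onto $\cS'(x_1)$ for some section $\cS'$.
\end{definition}

The blocks $\cS_0,\dots,\cS_k$ are flat. Flatness is preserved by products, inverses, intersections and differences, and by pasting along countably many invariant sets. By lemma \ref{inv} it is preserved by translation.

The {\bf type} of a finite list of sections at $\omega$ is the set of multiplicative relations among their phases, up to reordering the phases within each section. There are countably many types.

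\begin{lemma}\label{type} Every phase of a flat section is trivial or orthogonal to $\cY$. The type of a finite list of flat sections is $\cI$-measurable.
\end{lemma}

\begin{proof} The first claim holds because over $Z$ every such phase is matched with positive probability. For the second, on each part of a suitable partition of $B$, the type of the list at $x_0$ equals the type of another fixed list at $x_1$. By lemma \ref{mix} these two types are independent given $\cI_H$. Independent variables that are equal are constant.
\end{proof}

After shrinking $Z$ we may assume that any given finite collection of flat sections has bounded size.

\begin{proposition}\label{exact} After shrinking $Z$, there are flat sections $\cS,\mathcal T_1,\dots,\mathcal T_k$ of size at most some $q$, and distinct nonzero $e_1,\dots,e_k\in\Z^s$, with the following properties. The section $\cS$ is nonempty and consists of nontrivial phases. For a set of $(\omega,h)$ of positive measure,
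\begin{equation}\label{relation}
\cS\subseteq\prod_{i=1}^kh^{e_i}\mathcal T_i\quad\text{at }\omega.
\end{equation}
\end{proposition}

\begin{proof} Represent the $\cS_i$ by finitely many unimodular functions, set to $1$ outside $Z$. Let $\cA$ be generated by $\cY$ and all their translates. The space $L^2(\cA)$ is spanned over $\cY$ by monomials in these translates and their conjugates.

The conclusion of lemma \ref{up} fails for $\cA$ and $I=\{0,\dots,k\}$, because the $\cS_i$ contain a character with positive probability. So (\ref{prod}) fails for some monomials $b_0,\dots,b_k$.

For each $h$, the function $\prod_ib_i\circ h^{n_i}$ is again a monomial. By lemmas \ref{type} and \ref{sect}, its conditional expectation has modulus $0$ or $1$, as does that of each $b_i$. So with positive probability this product is trivial while some factor is not. Move that factor to position $0$. We obtain flat sections $\cS,\mathcal T_i$ such that, with positive probability, some nontrivial phase of $\cS$ lies in the right side of (\ref{relation}).

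Split $\cS$ into flat parts so that the expected number of nonempty parts is maximal. This is possible since its size is bounded and flatness is preserved by pasting. A flat subset of a part is then, on almost every orbit, either empty or the whole part. The trivial phase forms a flat subset, and for each $h$ so does the intersection with the right side of (\ref{relation}). Replace $\cS$ by a suitable part.
\end{proof}

\subsection{Unipotence}

Let $\Lambda\leq G$ be a countable subgroup. For almost every $\omega\in Z$, let $M_\omega$ be the abelian group, written additively, generated by the phases at $\omega$ of the sections $c\cS$ and $c\mathcal T_i$ with $c\in\Lambda$. Let $V_\omega\subseteq M_\omega\otimes\Q$ be the span of the sections $c\cS$.

A {\bf lift} of $\gamma\in\Lambda$ is an automorphism $\tilde\gamma$ of $M_\omega$ that maps $c\cS$ onto $\gamma c\cS$, and $c\mathcal T_i$ onto $\gamma c\mathcal T_i$, for all $c\in\Lambda$. {\it Every $\gamma$ has a lift.} Indeed, a finite list of sections has the same type at $\omega$ as its translate by $\gamma$ has at $\gamma\omega$. By lemma \ref{type} this is also the type of the translate at $\omega$. K\"onig's lemma combines these identifications.

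The statements below concern the types of countably many translates, and are proved for fixed group elements and almost every $\omega$. By lemma \ref{sect} they have versions that are jointly measurable in $\omega$ and the group elements. So by Fubini's theorem we may also fix $\omega$ and let the elements be random.

By (\ref{wm}) and lemma \ref{type}, for almost every $(\omega,c)$ and all $m\geq1$,
\begin{equation}\label{nofix}
mb\neq mb'\quad\text{whenever }b\in\cS,\ b'\in c\cS\text{ and }mb\neq0.
\end{equation}

Choose $w\in\Z^s$ such that the integers $m_i=e_i\cdot w$ are distinct and nonzero. Put $\ell=\max|m_i|$ and $L=\ell(2\ell+1)$.

For $v,c\in G$, a {\it shift} is a linear automorphism of the rational span of the sections $v^nc\cS$, $n\in\Z$, that maps each $v^nc\cS$ onto $v^{n+1}c\cS$. Lifts of $v$ induce shifts. We say that $U_N(v,c)$ holds at $\omega$ if some shift $\alpha$ satisfies $(\alpha^N-1)^L=0$. By lemma \ref{type}, $U_N(v,c)$ is equivalent to $U_N(c^{-1}vc,1)$.

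If $U_N(v,c)$ holds, then {\it every} shift satisfies this identity with $N$ replaced by a multiple $N^+$ that depends only on $N,L,q$. Indeed, the space is spanned by $NL$ of the sections. So the automorphisms that preserve every section form a group of order at most $(q!)^{NL}$. This group is normalized by $\alpha$, and any other shift differs from $\alpha$ by one of its elements. Hence all shifts have a common power with bounded exponent.

\begin{lemma}\label{vander} There are $N_0$ and a set $Z_1\subseteq Z$ of positive measure such that for $\omega\in Z_1$ the elements of $\cS$ have infinite order, and $\Theta_\omega=\{v:U_{N_0}(v,1)\}$ has positive measure.
\end{lemma}

\begin{proof} Let $\delta$ be the probability of (\ref{relation}), and choose $J$ with $\delta J/2>2\ell q^k$. Pick a random torus and independent elements $v,h_1,\dots,h_s$ in it. Each tuple $h(n)=(h_lv^{nw_l})_l$ has the law of $H$. So with positive probability, (\ref{relation}) holds for $h(n)$ for at least $\delta J/2$ values of $n\in[1,J]$.

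Fix a lift $\tilde v$ and an element $b\in\cS$. Since $h(n)^{e_i}=v^{nm_i}h^{e_i}$, for each of these $n$ we have
$$b=\sum_{i=1}^k\tilde v^{\,nm_i}b_i\qquad\text{with }b_i\in h^{e_i}\mathcal T_i.$$
The same tuple $(b_i)$ occurs for $2\ell+1$ values of $n$. Multiplying by $\tilde v^{\,n\ell}$ gives a linear system over $\Z[\tilde v^{\pm1}]$, in which $b$ is one of the unknowns, with the Vandermonde matrix $(\tilde v^{\,nm})$, $0\leq m\leq2\ell$. Its determinant therefore kills $b$. The determinant is a product of $L$ factors $\tilde v^n-\tilde v^{n'}$, so with $N_0=J!$ we get
$$(\tilde v^{N_0}-1)^Lb=0.$$

If $b$ had finite order $m$, the binomial theorem would give $\tilde v^{\,N_0mL!}b=b$. By (\ref{nofix}) this has probability zero, since nonzero powers of $v$ have absolutely continuous laws.
\end{proof}

The next lemma lets us spread a polynomial identity from a set of positive measure to the whole group.

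\begin{lemma}\label{return} Let $A,\Theta\subseteq G$ have positive measure and let $N\geq1$. For almost every $c$ there is a positive measure set of $t\in\Theta$ such that $ct^{Nn}\in A$ for infinitely many $n\geq1$. If $A$ has full measure, then for every $c$ and almost every $t$ we have $ct^{Nn}\in A$ for all $n\geq1$.
\end{lemma}

\begin{proof} Apply lemma \ref{mix} to right translations. For almost every $c$, the set of $t\in\Theta$ with $ct^N\in A$ has measure equal to the product of the measures of $A$ and $\Theta$. Poincar\'e recurrence, for each fixed $t$, gives the first claim. The second holds because each $t^{Nn}$ has an absolutely continuous law.
\end{proof}

Put $N_{i+1}=N_i^+$. We use two facts: the powers of a unipotent operator depend polynomially on the exponent, and a polynomial with values in a rational vector space that has infinitely many integer zeros vanishes identically.

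\begin{proposition}\label{unip} For all $v,c\in G$, the property $U_{N_4}(v,c)$ holds almost everywhere on $Z_1$.
\end{proposition}

\begin{proof} We first spread the property in $c$. Let $\Theta'_\omega$ be the set of $v$ for which $A=\{c:U_{N_0}(v,c)\}$ has positive measure. For $\omega\in Z_1$ the set $\Theta'_\omega$ has positive measure, since $c^{-1}vc$ is uniform when $v$ is.

Let $v\in\Theta'_\omega$. For $t\in\Theta_\omega$ and $b\in\cS$, the map $n\mapsto\tilde t^{\,N_1n}b$ is polynomial. For $i=1,2$, so is
$$R_i(n)=(\tilde v^{N_i}-1)^L\,\tilde c\,\tilde t^{\,N_1n}b.$$
By lemma \ref{return}, for almost every $c$ we can choose $t$ with $ct^{N_1n}\in A$ infinitely often. Then $R_1$ has infinitely many zeros, so $R_1(0)=0$. Hence $U_{N_1}(v,c)$ holds for almost every $c$.

Now let $c$ be arbitrary. By the second claim of lemma \ref{return} we can choose $t$ such that $U_{N_1}(v,ct^{N_1n})$ holds for all $n\geq1$. Then $R_2(0)=0$, so $U_{N_2}(v,c)$ holds. Consequently every lift of $v\in\Theta'_\omega$ satisfies $(\tilde v^{N_3}-1)^L=0$ on all of $V_\omega$.

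Next we spread the property in $v$. Fix $c$. For $u\in\Theta'_\omega$, any $v\in G$ and $i=3,4$, the operator
$$R_i(n)=\bigl((\tilde v\,\tilde u^{N_3n})^{N_i}-1\bigr)^L$$
on $V_\omega$ is polynomial in $n$. For almost every $v$ we can choose $u$ with $vu^{N_3n}\in\Theta'_\omega$ infinitely often. Then $R_3(0)=0$, so $U_{N_3}(v,c)$ holds for almost every $v$.

Finally let $v$ be arbitrary, and choose $u$ such that $U_{N_3}(vu^{N_3n},c)$ holds for all $n\geq1$. Then $R_4(n)$ kills $c\cS$ for all $n\geq1$, and hence for $n=0$.
\end{proof}

\subsection{Nilpotency}

We use Zelmanov's theorem \cite{Ze}: a Lie algebra over a field of characteristic zero in which $(\mathrm{ad}\,Y)^m=0$ for every element $Y$ is nilpotent, of class bounded in terms of $m$. Let $d$ be the bound for $m=2L-1$.

Fix a countable subgroup $\Lambda\leq G$ and a typical $\omega\in Z_1$. Let $\tilde\Lambda$ be the group of automorphisms of $V_\omega$ induced by lifts, and put $N=N_5$. By proposition \ref{unip},
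\begin{equation}\label{identity}
(g^N-1)^L=0\qquad\text{for every }g\in\tilde\Lambda.
\end{equation}

Let $\mathfrak g$ be the rational span of the operators $\log(g^N)$, $g\in\tilde\Lambda$. It is invariant under conjugation by $\exp(jX)$ for each of these logarithms $X$ and each $j\in\Z$. Taking the coefficient of $j$ shows that $\mathfrak g$ is a Lie algebra.

Let $X_1,\dots,X_m$ be such logarithms. Apply (\ref{identity}) to $g=\exp(j_1X_1)\cdots\exp(j_mX_m)$. This gives a polynomial identity in the integers $j_1,\dots,j_m$. Its homogeneous part of degree $L$ is
$$N^L(j_1X_1+\dots+j_mX_m)^L=0.$$
So $Y^L=0$, and hence $(\mathrm{ad}\,Y)^{2L-1}=0$, for every $Y\in\mathfrak g$. By Zelmanov's theorem $\mathfrak g$ is nilpotent of class at most $d$. Its elements are nilpotent operators, so by the Baker--Campbell--Hausdorff formula the $N$-th powers in $\tilde\Lambda$ generate a nilpotent group of class at most $d$.

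Now let $g_0,\dots,g_d$ be independent random elements of $G$ and put
$$c=[\dots[[g_0^N,g_1^N],g_2^N],\dots,g_d^N].$$
For almost every $\omega\in Z_1$, some lift of $c$ acts trivially on $V_\omega$, and it maps $\cS$ onto $c\cS$. So for $b\in\cS$ there are $b'\in c\cS$ and $m\geq1$ with $mb=mb'$. Here $mb\neq0$, since $b$ has infinite order. The law of $c$ is absolutely continuous, so this contradicts (\ref{nofix}). The induction is complete, and theorems \ref{prog}, \ref{gow} and \ref{rel} follow. \hfill$\square$

\end{document}
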